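\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dist}{\mathsf d}

\title{Diffeomorphic Matching at the Critical Sobolev Order:\\
Smooth Geodesics on the Circle and a Gap Caused by Exotic Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Diffeomorphic matching looks for a vector field of least $H^s$ energy whose flow reaches a given target. We study the critical order $s=d/2+1$, at which the fields are no longer Lipschitz, and ask whether a smooth target is reached by a smooth optimal flow. The answer depends on the dimension. On the circle it is positive: landmark geodesics converge to smooth minimizers. In particular, the Weil--Petersson geodesic between two smooth planar shapes is smooth, and it is the limit of teichon geodesics. In every dimension $d\ge2$, we show that all compactly supported diffeomorphisms, including exotic ones, are reached with finite energy. When exotic diffeomorphisms exist, for instance for $d=6$, the answer is then negative. There are smooth targets, isotopic to the identity, for which all minimizers are singular and the infimum over smooth paths is strictly larger than the minimum. The metric completion of the smooth group then fails to embed in the group of homeomorphisms.
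\end{abstract}

\section{Introduction}

Large deformation matching measures a diffeomorphism by the least energy of a time-dependent vector field that generates it \cite{DGM}. For Sobolev norms of order $s>d/2+1$, Bruveris and Vialard \cite{BV} identified the resulting geometry. The flows form the identity component of the group of $H^s$ diffeomorphisms, the matching distance is the Riemannian distance of this group, the group is complete, and minimizing geodesics exist. Bruveris \cite{Bru} asked whether a geodesic is as smooth as its endpoints, and proved this when they are not conjugate.

These arguments do not apply at the critical order $s=d/2+1$, where Sobolev diffeomorphisms do not form a group (see the discussion in \cite{BKP}). This order includes the $H^2$ metric in the plane and the Weil--Petersson metric, which Sharon and Mumford \cite{SM} proposed for comparing smooth planar shapes. Gay-Balmaz and Ratiu \cite{GBR} proved that two shapes are joined by a unique Weil--Petersson geodesic. Their geodesic lives in the Hilbert completion constructed by Takhtajan and Teo \cite{TT}, whose points are in general not $C^1$ curves. Smoothness is known for the initial-value problem, by Preston and Washabaugh \cite{PW} for this metric and by Bauer, Kolev and Preston \cite{BKP} for other $H^{3/2}$ metrics. We know of no corresponding result for the boundary-value problem, nor of a convergence proof for the particle approximations (``teichons'') of Kushnarev and Narayan \cite{Ku,KN}.

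In this paper we solve the boundary-value problem on the circle, and we show that the analogous statement is false in general dimension.
\begin{itemize}
\item Any two smooth orientation-preserving diffeomorphisms of the circle are joined by a smooth minimizing $H^{3/2}$ geodesic (Theorem \ref{th:circle}). The Weil--Petersson geodesic between smooth shapes is smooth, and optimal teichon flows converge to it (Corollary \ref{cor:wp}).
\item For $d\ge2$, every compactly supported diffeomorphism of $\R^d$, isotopic to the identity or not, is the flow of a field in $L^2([0,1],H^{d/2+1})$ (Theorem \ref{th:alex}).
\item If the group of these diffeomorphisms is disconnected, some smooth targets in its identity component have only singular minimizers, and the matching distance is strictly smaller than the Riemannian distance (Theorem \ref{th:gap}). This covers all even $d\geq6$ other than $60$.
\end{itemize}

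Several ingredients come from earlier work. Landmark matching is classical \cite{JM}, and the passage to the limit along nested sets of particles follows Richardson and Younes \cite[Theorem 1]{RY}. The Lagrangian equation \eqref{eq:lag} below, with an energy bound on its right-hand side, is the main tool of \cite{PW,BKP}; we use it as a two-point problem and show that its right-hand side gains regularity. In higher dimensions we make diffeomorphisms small by conjugation, as in the theory of distortion \cite{CF,Av} and in the squeezing constructions of \cite{JeM}. We remove errors by iterated commutators, as in the Solovay--Kitaev algorithm \cite{DN}. The final example is modeled on the dipoles that cause the gap phenomenon for harmonic maps \cite{HL,BBC}.

Section \ref{sec:setup} sets up the variational problem. Sections \ref{sec:particles} and \ref{sec:small} describe the two mechanisms informally. All statements and proofs are in section \ref{sec:proofs}, apart from a Fourier computation placed in the appendix. Section \ref{sec:disc} lists what remains open.

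\section{Mathematical Setup}\label{sec:setup}

We work on the circle $\T=\R/2\pi\mathbb Z$, or on $\R^d$ with $d\ge2$, and we always take $s=d/2+1$. On $\R^d$, $V$ denotes $H^s(\R^d,\R^d)$ with any equivalent Hilbert norm, and $\Diff_c$ is the group of smooth compactly supported diffeomorphisms. On the circle, $V=H^{3/2}(\T)$ with
\begin{equation}\label{eq:a}
\|v\|_V^2=\sum_{k\in\mathbb Z}a(k)|\hat v(k)|^2,\qquad a(k)=a(-k)>0,\qquad \big|a(k)-|k|^3\big|\le C\br k,
\end{equation}
where $\br k=1+|k|$. Examples are $a(k)=(1+k^2)^{3/2}$ and $a(k)=1+|k|^3$.

Each $v\in L^2([0,1],V)$ has a flow of homeomorphisms, defined by $\partial_t\varphi^v=v\circ\varphi^v$ and $\varphi^v(0)=\id$ (see section \ref{sec:prelim}). The matching problem with target $\psi$ is
\begin{equation}\label{eq:P}
\int_0^1\|v(t)\|_V^2\,dt\longrightarrow\min\quad\text{subject to }\varphi^v(1)=\psi .
\end{equation}
The \emph{length} of $v$ is $\int_0^1\|v(t)\|_V\,dt$. We let $\dist(\psi)$ be the infimum of the lengths of the fields with $\varphi^v(1)=\psi$. By reparametrization of time, $\dist(\psi)^2$ is the infimum in \eqref{eq:P}. We let $\dist_\infty(\psi)\ge\dist(\psi)$ be the infimum over smooth compactly supported fields. This is the Riemannian distance from $\id$ to $\psi$ in the smooth group. Both functions are subadditive under composition and invariant under inversion.

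We call $v\in L^2([0,1],V)$ \emph{regular} if it also belongs to $L^1([0,1],C^1_b)$, where $C^1_b$ consists of the $C^1$ fields that are bounded together with their derivative. Above the critical order, every field of finite energy is regular.

\section{Landmarks and Singular Solutions}\label{sec:particles}

Fix a dense sequence of distinct points $x^0_1,x^0_2,\dots$, and keep only $n$ of the constraints in \eqref{eq:P}:
\begin{equation}\label{eq:Pn}
\int_0^1\|v(t)\|_V^2\,dt\longrightarrow\min\quad\text{subject to }\varphi^v(1,x^0_k)=\psi(x^0_k),\quad k\le n .
\end{equation}
On the circle, the reproducing kernel of $V$ is $K(x-y)$, with $K(x)=\sum_ke^{ikx}/a(k)$. The solutions of \eqref{eq:Pn} take the form
\begin{equation}\label{eq:ham}
v(t,x)=\sum_{l=1}^nK(x-x_l(t))z_l(t),\qquad \dot x_k=v(t,x_k),\qquad \dot z_k=-z_k\,\partial_xv(t,x_k),
\end{equation}
with distinct positions $x_k(t)$. We refer to such fields as \emph{particle solutions}. They satisfy
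\begin{equation}\label{eq:transport}
\partial_tp+v\,\partial_xp=F(v,v),\qquad p=\partial_xv,
\end{equation}
where $F$ is the symmetric bilinear map given by $\widehat{F(u,u')}(\zeta)=\sum_{\xi+\eta=\zeta}f(\xi,\eta)\hat u(\xi)\hat u'(\eta)$ and
\begin{equation}\label{eq:f}
f(\xi,\eta)=\frac{\zeta}{2a(\zeta)}\Big((\xi+\zeta)a(\eta)+(\eta+\zeta)a(\xi)\Big)-\frac{\xi^2+\eta^2}2,\qquad\zeta=\xi+\eta .
\end{equation}
In terms of $\varphi=\varphi^v$ and $w=\log\partial_x\varphi$, this reads
\begin{equation}\label{eq:lag}
\partial_tw=p\circ\varphi,\qquad \partial_t^2w=F(v,v)\circ\varphi .
\end{equation}
As the particles fill the circle, $w$ acquires the boundary values $w(0)=0$ and $w(1)=\log\psi'$. Solving \eqref{eq:lag} with these values gives
\begin{equation}\label{eq:green}
p(t)\circ\varphi(t)=\log\psi'+\int_0^1\Gamma(t,\tau)\,F(v(\tau),v(\tau))\circ\varphi(\tau)\,d\tau,\qquad \Gamma(t,\tau)=\mathbf 1_{\tau<t}-(1-\tau).
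\end{equation}
The term $F(v,v)$ is bounded by the energy, and it is smoother than $p$. This is why the limit will be as smooth as $\psi$.

\section{Deformations at Small Scales}\label{sec:small}

For a map or a vector field $h$ on $\R^d$, write
\[
h^{[k]}(x)=4^{-k}h(4^kx).
\]
The homogeneous $\dot H^s$ norm of a field is invariant under this rescaling. Alexander's isotopy $k\mapsto f^{[k]}$, which shrinks a diffeomorphism $f$ to a point, therefore pays a fixed price at each scale and has infinite length.

A logarithmic cutoff, however, allows one to apply a linear strain of ratio $n^2$ to the ball of radius $4^{-n/2}$ at the cost $n^{-1/2}\log n$. If $d\ge2$, this strain turns a shear into a tiny shear, and one strain serves many scales at once. Volume-preserving maps are well approximated by short words in shears. The scales from $n$ to $2n$ can then be crossed at a total cost $O(n^{-1/4})$, which is summable over dyadic $n$.

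Thus a flow of small energy can create an exotic diffeomorphism near one point, and its inverse near another. A regular flow can only create the two together, and must then separate them. We will see that this has a definite cost.

\section{Rigorous Results}\label{sec:proofs}

\subsection{Notation and Preliminary Results}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants that may change from line to line. The Cauchy--Schwarz inequality in Fourier variables gives, for $u\in V$,
\begin{equation}\label{eq:loglip}
\|u\|_\infty\le C\|u\|_V,\qquad |u(x)-u(y)|\le C\|u\|_V\,|x-y|\sqrt{\log(e+1/|x-y|)} .
\end{equation}
By Osgood's criterion, every $v\in L^2([0,1],V)$ has a unique flow of homeomorphisms. If $\rho(t)$ is the distance between two trajectories, then $\sqrt{\log(e+1/\rho(t))}$ has derivative at most $C\|v(t)\|_V$ in absolute value. Consequently
\begin{equation}\label{eq:sep}
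\rho(t)\ge c\min(\rho(t'),1)^2\qquad(t,t'\in[0,1]),
\end{equation}
where $c$ depends only on an upper bound for the length of $v$.

\begin{lemma}\label{lem:weak}
If $v_n\rightharpoonup v$ in $L^2([0,1],V)$, then $\varphi^{v_n}\to\varphi^v$ locally uniformly in $(t,x)$. Hence \eqref{eq:P} has a solution whenever $\dist(\psi)<\infty$, and $\dist$ is lower semicontinuous under pointwise convergence.
\end{lemma}

\begin{proof}
By \eqref{eq:loglip} and \eqref{eq:sep} the flows are equicontinuous. Let $\varphi$ be the limit of a subsequence. In the identity $\varphi^{v_n}(t,x)=x+\int_0^tv_n(\tau,\varphi^{v_n}(\tau,x))d\tau$, replacing $\varphi^{v_n}$ by $\varphi$ in the integral makes an error that tends to zero, by \eqref{eq:loglip}. The new integral is a bounded linear function of $v_n$. So $\varphi$ is the flow of $v$. The other statements follow from weak compactness and the lower semicontinuity of the norm.
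\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:F}
On the circle, under assumption \eqref{eq:a},
\begin{enumerate}
\item[(a)] $F$ is bounded from $V\times V$ to $C^0(\T)$;
\item[(b)] $F$ is bounded from $V\times H^{\sigma+1}$ to $H^\sigma$ for $\sigma\in\{1/2,3/4\}$;
\item[(c)] $F$ is bounded from $H^{\rho+1}\times H^{\rho+1}$ to $H^{\rho+1/4}$ for every $\rho\ge3/4$.
\end{enumerate}
\end{lemma}

\subsection{Convergence of the Relaxed Problems}

\begin{theorem}\label{th:land}
Assume that $\dist(\psi)<\infty$. Then \eqref{eq:Pn} has solutions $v_n$, and their energies increase to $\dist(\psi)^2$. Every subsequence of $(v_n)$ has a further subsequence that converges strongly in $L^2([0,1],V)$ to a solution of \eqref{eq:P}. On the circle, each $v_n$ is a particle solution.
\end{theorem}

\begin{proof}
The first part is the argument of \cite[Theorem 1]{RY}, with Lemma \ref{lem:weak} in place of the Lipschitz theory. That lemma gives existence. The energies are nondecreasing and at most $\dist(\psi)^2$. A weak cluster point $v$ satisfies $\varphi^v(1)=\psi$ on a dense set, hence everywhere, and its energy is at most the limit of the energies. So $v$ solves \eqref{eq:P}, the norms converge, and the convergence is strong.

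On the circle, $1/a(k)=|k|^{-3}+O(|k|^{-5})$. Thus $K$ is $C^1$, satisfies $K'(0)=0$, and is $C^3$ away from $0$. For distinct points, the matrix $\mathcal K(x)=(K(x_k-x_l))$ is positive definite. The field of least norm with values $\dot x_k$ at the points $x_k$ is $\sum_lK(\cdot-x_l)z_l$, where $z=\mathcal K(x)^{-1}\dot x$, and its squared norm is $\dot x\cdot\mathcal K(x)^{-1}\dot x$. The trajectories $x_k(t)=\varphi^{v_n}(t,x_k^0)$ therefore minimize the energy of the $C^3$ Riemannian metric $\mathcal K^{-1}$ on configurations of distinct points. They satisfy its Hamiltonian equations, which are \eqref{eq:ham}.
\end{proof}

\subsection{Regularity on the Circle}

\begin{proposition}\label{prop:reg}
Let $v_n$ be particle solutions that converge to $v$ in $L^2([0,1],V)$. If $\psi=\varphi^v(1)$ is a smooth diffeomorphism, then $v\in C^\infty([0,1]\times\T)$.
\end{proposition}

\begin{proof}
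\emph{Step 1: particle solutions satisfy \eqref{eq:lag}.} We drop the index $n$ in this step. We have $a(\zeta)\hat v(\zeta)=\sum_kz_ke^{-i\zeta x_k}$, so that $v\in C([0,1],H^2)$. Differentiating with \eqref{eq:ham} yields
\[
a(\zeta)\,\partial_t\hat v(\zeta)=-i\sum_{\xi+\eta=\zeta}(\xi+\zeta)\,a(\eta)\,\hat v(\xi)\hat v(\eta),
\]
and the series converges absolutely. For $\zeta=0$ its terms are odd in $\xi$, so the mean of $v$ is constant. Multiplying by $i\zeta/a(\zeta)$, adding the Fourier coefficient of $v\,\partial_x^2v$ and symmetrizing gives \eqref{eq:transport}. Here $p\in C([0,1],H^1)\cap C^1([0,1],L^2)$ and the flow is $C^1$, so the chain rule gives \eqref{eq:lag}. Finally, $\|v(t)\|_V^2$ is twice the Hamiltonian and does not depend on $t$.

\emph{Step 2: the limit satisfies \eqref{eq:green}.} Let $\varphi_n=\varphi^{v_n}$ and $\varphi=\varphi^v$. Step 1 gives
\[
\partial_x\varphi_n(t)=\exp\big(t\,\partial_xv_n(0)+r_n(t)\big),\qquad r_n(t)=\int_0^t(t-\tau)F(v_n,v_n)\circ\varphi_n\,d\tau .
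\]
By Lemmas \ref{lem:weak} and \ref{lem:F}(a), $r_n$ converges uniformly to the continuous function $r$ defined in the same way from $v$. The functions $\partial_xv_n(0)$ are bounded in $H^{1/2}$, by conservation of energy. Along a subsequence they converge almost everywhere to some $p_0$. Trudinger's inequality bounds $\exp|\partial_xv_n(0)|$ in $L^2$. Hence $\partial_x\varphi_n(t)$ converges in $L^1$, and
\[
\partial_x\varphi(t)=\exp(tp_0+r(t)).
\]
Taking $t=1$ shows that $p_0=\log\psi'-r(1)$, which is continuous. So $w=\log\partial_x\varphi$ belongs to $C^1([0,1],C^0)$, and $\partial_tw$ is the right-hand side of \eqref{eq:green}. Differentiating $\varphi(t,x)-\varphi(t,0)=\int_0^xe^{w}$ in $t$ shows that, for almost every $t$, the field $v(t)$ is $C^1$ and $p\circ\varphi=\partial_tw$. This proves \eqref{eq:green}. It also shows that $\varphi(t)$ and its inverse are Lipschitz, uniformly in $t$.

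\emph{Step 3: a first gain.} Composition with $\varphi(t)^{\pm1}$ is uniformly bounded on $H^\sigma$ for $0<\sigma<1$, as one sees from the double-integral form of the norm. Write $v=v^\flat+v^\sharp$, where $v^\flat$ contains the frequencies $|k|\le\Lambda$. Let $Iq$ be the primitive of $q-\hat q(0)$ with mean zero, so that $v=\hat v(0)+Ip$. Define the linear operator
\[
(\mathcal Tq)(t)=\Big(\int_0^1\Gamma(t,\tau)\,F\big(v^\sharp(\tau),Iq(\tau)\big)\circ\varphi(\tau)\,d\tau\Big)\circ\varphi(t)^{-1}.
\]
By Lemma \ref{lem:F}(b), its norm on $L^2([0,1],H^\sigma)$ is at most $C\|v^\sharp\|_{L^2([0,1],V)}$ for both $\sigma=1/2$ and $\sigma=3/4$. Choose $\Lambda$ so that this is at most $1/2$.

Equation \eqref{eq:green} says that $p=q_0+\mathcal Tp$, where $q_0$ is the right-hand side of \eqref{eq:green}, with $F(v,v)$ replaced by $F(v,v^\flat)+F(v^\sharp,\hat v(0))$, composed with $\varphi(t)^{-1}$. Lemma \ref{lem:F}(b) shows that $q_0\in L^2([0,1],H^{3/4})$. Since $p\in L^2([0,1],H^{1/2})$, we have $p=\sum_j\mathcal T^jq_0$, and this series also converges in $L^2([0,1],H^{3/4})$. Using Lemma \ref{lem:F}(b) and \eqref{eq:green} once more, we get $w\in C^1([0,1],H^{3/4})$.

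\emph{Step 4: iteration.} Suppose that $w\in C^1([0,1],H^\rho)$ with $\rho\ge3/4$. Then $\varphi$ is a continuous path of $H^{\rho+1}$ diffeomorphisms. Since $\rho+1>3/2$, so is $\varphi^{-1}$, and composition with either path is uniformly bounded on $H^\sigma$ for $0\le\sigma\le\rho+1$ \cite{IKT}. Thus $v\in L^2([0,1],H^{\rho+1})$. Lemma \ref{lem:F}(c) and \eqref{eq:green} give $w\in C^1([0,1],H^{\rho+1/4})$. By induction, $p\in C([0,1],C^\infty)$.

The mean of $v$ is constant. Equation \eqref{eq:transport} passes to the limit in the sense of distributions, because $v\,\partial_xp=\partial_x(vp)-p^2$. Differentiating it repeatedly gives smoothness in time.
\end{proof}

Combining this with Theorem \ref{th:land} and right invariance, we obtain the following result.

\begin{theorem}\label{th:circle}
Assume \eqref{eq:a}. For every smooth orientation-preserving diffeomorphism $\psi$ of the circle, all cluster points of the solutions of \eqref{eq:Pn} are smooth solutions of \eqref{eq:P}. In particular $\dist_\infty(\psi)=\dist(\psi)$, and any two such diffeomorphisms are joined by a smooth minimizing geodesic.
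\end{theorem}

We turn to the Weil--Petersson metric. Let $G=\mathrm{PSL}_2(\R)$ act on the circle by M\"obius maps. Conformal welding identifies smooth planar shapes, modulo translations and scalings, with the cosets $G\psi$ of smooth orientation-preserving diffeomorphisms \cite{SM}. Take $a(k)=|k|^3-|k|$ for $|k|\ge2$ and $a(k)=1$ for $|k|\le1$; this satisfies \eqref{eq:a}. Let $P$ be the projection on the modes $|k|\le1$, which span the Lie algebra of $G$. The Weil--Petersson seminorm is $\|v\|_{WP}=\|(1-P)v\|_V$. It is invariant under push-forward by $G$. We use the result of \cite{GBR} that any two points of the Takhtajan--Teo completion are joined by a unique geodesic, the geodesic equation being the Euler--Weil--Petersson equation.

\begin{corollary}\label{cor:wp}
The Weil--Petersson geodesic between two smooth shapes is a smooth path of smooth shapes. Suppose that the shapes are $G$ and $G\psi$. For $n\ge3$, let $v_n$ minimize $\int_0^1\|v\|_V^2dt$ under the constraint that, for some $\mu\in G$, $\varphi^v(1,x_k^0)=\mu(\psi(x_k^0))$ for all $k\le n$. Then $v_n$ is a teichon solution, that is, a particle solution with $Pv_n=0$, and $v_n$ converges in $L^2([0,1],V)$ to the velocity of the geodesic.
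\end{corollary}

\begin{proof}
By right invariance we may assume that the first shape is $G$. We will use twice that the M\"obius maps which keep three given points at mutual distances at least $c$ form a compact set.

Given $v\in L^2([0,1],V)$, solve $\dot\mu=-(P\mu_*v)\circ\mu$ in $G$, with $\mu(0)=\id$. The path $\mu(t)\circ\varphi^v(t)$ has velocity $(1-P)\mu_*v$, whose norm in $V$ is $\|v\|_{WP}$. Applying \eqref{eq:sep} to this path and to $\varphi^v$ shows that $\mu$ stays in a compact set, so it exists on $[0,1]$. Therefore, when the endpoint is only prescribed modulo $G$, the $V$ energy and the Weil--Petersson energy have the same infimum, and every minimizer of the former satisfies $Pv=0$.

By \eqref{eq:sep} again, an energy bound confines the map $\mu$ in the constraint to a compact set. The proof of Theorem \ref{th:land} thus applies. The minimizers $v_n$ exist and are particle solutions, and subsequences converge strongly to fields $v$ that minimize the energy subject to $\varphi^v(1)\in G\psi$. Such a limit is smooth, by Proposition \ref{prop:reg}. It minimizes the Weil--Petersson energy, so it solves the Euler--Weil--Petersson equation, and $G\varphi^v(t)$ is the unique geodesic from $G$ to $G\psi$. The conditions $Pv=0$ and $\varphi^v(0)=\id$ determine $v$ from this geodesic. Hence the whole sequence converges.
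\end{proof}

\subsection{An Alexander Trick of Finite Length}

From now on we work on $\R^d$, with $d\ge2$.

\begin{theorem}\label{th:alex}
Let $f\in\Diff_c$ preserve volume and be supported in $(1,3)^d$. For $n$ large enough and all $n'\ge n$,
\begin{equation}\label{eq:alex}
\dist_\infty\big(f^{[n]}\circ(f^{[n']})^{-1}\big)\le Cn^{-1/4},\qquad \dist(f^{[n]})\le Cn^{-1/4}.
\end{equation}
Moreover, every element of $\Diff_c$ is equal to $\varphi^v(1)$ for some $v\in L^2([0,1],V)$.
\end{theorem}

The proof needs two lemmas. A \emph{box} is a set $Q=[\alpha,\beta]^d$ with $0<\alpha<\beta$. A \emph{shear in $Q$} with direction $i$ is a field $A=p\,e_i$, where $p$ is smooth, does not depend on $x_i$, and vanishes unless $x_h\in[\alpha,\beta]$ for all $h\ne i$. Its time-one flow is $\id+A$, which preserves volume. For shears $A$ and $B$ with different directions, put
\[
\gamma(A,B)=(\id-B)\circ(\id-A)\circ(\id+B)\circ(\id+A).
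\]
If $|A|,|B|\le\delta$, then $\gamma(A,B)$ is supported in $[\alpha-\delta,\beta+\delta]^d$. Indeed, for a starting point outside this set, one of the two shears vanishes at all the points visited.

\begin{lemma}\label{lem:words}
Given an integer $r\ge2$ and a box $Q$, there are a box $Q'$ and constants $C,\varepsilon_*>0$ with the following property. Let $h\in\Diff_c$ preserve volume, be supported in $Q$, and satisfy $\|h-\id\|_{C^{2r+15}}\le\varepsilon\le\varepsilon_*$. Then, for every integer $L\ge1$, we have $h=h'\circ W$, where
\begin{itemize}
\item $W$ is a product of at most $CL$ maps $\gamma(A,B)$, with $A,B$ shears in $Q'$ of $C^r$ norm at most $1$;
\item $h'$ preserves volume, is supported in $Q'$, and $\|h'-\id\|_{C^r}\le C(\varepsilon^{3/2}+\varepsilon L^{-10})$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u=h-\id$. From $\det(I+Du)=1$ we get $\|\operatorname{div}u\|_{C^r}\le C\varepsilon^2$. We identify $u$ with a $(d-1)$-form and apply the homotopy formula of the Poincar\'e lemma with compact supports \cite[\S4]{BT}. Its operator consists of integrations in single variables and multiplications by bump functions, so it preserves supports in $Q$ and is bounded on each $C^m$. This gives functions $\Omega_{ij}$, supported in $Q$, with $\|\Omega_{ij}\|_{C^{2r+15}}\le C\varepsilon$ and
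\[
u=\sum_{i<j}\big(\partial_j\Omega_{ij}\,e_i-\partial_i\Omega_{ij}\,e_j\big)+O(\varepsilon^2)\quad\text{in }C^r .
\]

Fix $i<j$, and let $\omega\in C_c^\infty((3\alpha/4,3\beta/2))$ equal $1$ on $[\alpha,\beta]$. Expand $-\Omega_{ij}$ in the variable $x_i\in[0,2\beta]$ in the real trigonometric basis $(\theta_l)_{l\ge1}$, and call the coefficients $p_l$. With $q_l=\theta_l(x_i)\prod_{h\ne j}\omega(x_h)$, we have $-\Omega_{ij}=\sum_lp_lq_l$. Here $p_l$ does not depend on $x_i$, $q_l$ does not depend on $x_j$, and
\[
\|p_l\|_{C^{r+3}}\le C\varepsilon\, l^{-r-12},\qquad\|q_l\|_{C^m}\le C_ml^m .
\]
The shears $A_l=\varepsilon^{-1/2}l^{r+5}p_le_i$ and $B_l=\varepsilon^{1/2}l^{-r-5}q_le_j$ have $C^{r+3}$ norms at most $C\varepsilon^{1/2}l^{-2}$. Their bracket is
\[
[A_l,B_l]:=DB_l\,A_l-DA_l\,B_l=\partial_i(p_lq_l)e_j-\partial_j(p_lq_l)e_i .
\]
So the brackets add up to $\partial_j\Omega_{ij}e_i-\partial_i\Omega_{ij}e_j$, and those with $l>L$ contribute $O(\varepsilon L^{-10})$ in $C^r$. Taylor's formula gives
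\[
\gamma(A_l,B_l)=\id+[A_l,B_l]+O(\varepsilon^{3/2}l^{-6})\quad\text{in }C^{r+1}.
\]

Let $W$ be the product of these maps over $i<j$ and $l\le L$. The $C^{r+1}$ distances of the factors to the identity have sum $O(\varepsilon)$. For $\|U\|_{C^r}\le1$ one has $\|u'\circ(\id+U)-u'\|_{C^r}\le C\|u'\|_{C^{r+1}}\|U\|_{C^r}$. By induction on the number of factors, $W-\id$ is therefore the sum of their displacements, up to $O(\varepsilon^2)$ in $C^r$, uniformly in $L$. Hence $\|h-W\|_{C^r}\le C(\varepsilon^{3/2}+\varepsilon L^{-10})$. Set $h'=h\circ W^{-1}$, so that $h'-\id=(h-W)\circ W^{-1}$. For small $\varepsilon_*$, all claims hold with $Q'=[\alpha/2,2\beta]^d$.
\end{proof}

We now apply one map at many scales simultaneously. Let $n$ be large and $m=\lceil3\log n\rceil$. Let $J\subset[n,2n)$ be a set of integers that are congruent modulo $m$. Put $\mathcal A=\{n^{-1}\le|x|\le n^3\}$. Since $4^m>n^4$, the sets $4^{-k}\mathcal A$, $k\in J$, are disjoint. For $h\in\Diff_c$ supported in $\mathcal A$, define
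\[
\Pi h=\prod_{k\in J}h^{[k]},\qquad\ell(h)=\dist_\infty(\Pi h).
\]
The map $\Pi$ is a homomorphism, so $\ell$ is subadditive. If $h$ is the time-one flow of a field $X$ supported in $\mathcal A$, then $\Pi h$ is the time-one flow of $\sum_{k\in J}X^{[k]}$. Scaling gives $\|X^{[k]}\|_V\le C\|X\|_V$ for $k\ge0$, and therefore
\begin{equation}\label{eq:triv}
\Big\|\sum_{k\in J}X^{[k]}\Big\|_V\le Cn\|X\|_V .
\end{equation}

\begin{lemma}\label{lem:cost}
Let $Q$ be a box and $r=\lceil s\rceil$. For large $n$, uniformly in $J$:
\begin{enumerate}
\item[(a)] $\ell(h)\le Cn\|h-\id\|_{C^r}$ if $h$ is supported in $Q$ and this norm is small enough;
\item[(b)] $\ell(\gamma(A,B))\le Cn^{-1/2}\log n$ if $A,B$ are shears in $Q$ of $C^r$ norm at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:triv} to the velocity of the path $\id+t(h-\id)$.

For (b), let $\chi\in C_c^\infty((-2,2))$ take values in $[0,1]$ and equal $1$ on $[-1,1]$. If $A=p\,e_i$, put $\tilde A=\chi(x_i/n^2)A$, and define $\tilde B$ in the same way. Both fields are supported in $\mathcal A$; this uses $d\ge2$. The commutator of their time-one flows is exactly $\gamma(A,B)$. Indeed, both commutators fix the points outside the $1$-neighborhood of $Q$ in the maximum norm, by the argument preceding Lemma \ref{lem:words}, and the other points only visit places where the cutoffs equal $1$. So it suffices to bound $\ell(\exp\tilde A)$.

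Let $E$ be the linear map that divides the $i$th coordinate by $n^2$. Then $E_*\tilde A=n^{-2}\chi(x_i)\,p\,e_i$ has norm $O(n^{-2})$ in $V$. As $E$ commutes with dilations, \eqref{eq:triv} gives
\begin{equation}\label{eq:conj}
\dist_\infty\big(E\circ\Pi(\exp\tilde A)\circ E^{-1}\big)\le C/n .
\end{equation}

We now realize $E$ near the origin. Let $Y\in C_c^\infty(\R^d,\R^d)$ equal $-x_ie_i$ on the unit ball, and set
\[
N=\lfloor n/2\rfloor,\qquad S=\frac1N\sum_{k=0}^{N-1}Y^{[k]} .
\]
The Fourier transform of $Y^{[k]}$ is $4^{-k(d+1)}\hat Y(4^{-k}\xi)$. With scale invariance, this gives $|\langle Y^{[j]},Y^{[k]}\rangle_{\dot H^s}|\le C4^{-|j-k|}$. The $L^2$ norms of the $Y^{[k]}$ are summable. Hence $\|S\|_V\le Cn^{-1/2}$.

On the ball of radius $4^{-N}$ we have $S=-x_ie_i$. The flow $\Phi$ of $S$ at time $2\log n$ thus equals $E$ on that ball, and $\dist_\infty(\Phi)\le Cn^{-1/2}\log n$. The ball contains the support of $\Pi(\exp\tilde A)$, because $n^34^{-n}<4^{-N}$. We may therefore replace $E$ by $\Phi$ in \eqref{eq:conj}, and we obtain $\ell(\exp\tilde A)\le2\dist_\infty(\Phi)+C/n$.
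\end{proof}

\begin{proof}[Proof of Theorem \ref{th:alex}]
The maps $g_t=f\circ(f^{[t]})^{-1}$, $0\le t\le1$, form a smooth path of volume-preserving diffeomorphisms supported in $[1/4,3]^d$. It goes from $\id$ to $g:=g_1$. Let $L=\lceil n^{1/10}\rceil$. Cutting the path into $L$ equal parts writes $g$ as a product of $L$ volume-preserving maps, each within $O(n^{-1/10})$ of the identity in every $C^r$ norm.

Apply Lemma \ref{lem:words} seven times in succession to each of these maps. We use the orders $r_7=\lceil s\rceil$ and $r_j=2r_{j+1}+15$ for $j=6,\dots,0$. After $j$ steps, the remainder is supported in a box independent of $n$, and its distance to the identity in $C^{r_j}$ is at most
\[
\varepsilon_j=C_j\,n^{-(3/2)^j/10}.
\]
To check the induction, note that $L^{-10}\le1/n\le C\varepsilon_j^{1/2}$ for $j\le6$. Since $(3/2)^7>15$, the last remainder has $\ell\le Cn\varepsilon_7\le Cn^{-1/2}$, by Lemma \ref{lem:cost}(a). The seven steps use $O(L)$ commutators. Lemma \ref{lem:cost}(b) now yields
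\[
\ell(g)\le CL^2n^{-1/2}\log n\le Cn^{-3/10}\log n .
\]

The maps $f^{[k]}$, for integers $k$, have disjoint supports. They commute, and so do the maps $g^{[k]}=f^{[k]}\circ(f^{[k+1]})^{-1}$. If $n\le n'\le2n$, then
\[
f^{[n]}\circ(f^{[n']})^{-1}=\prod_{n\le k<n'}g^{[k]} .
\]
Sorting the indices modulo $m$ writes this as a product of at most $m$ maps of the form $\Pi g$. Its distance $\dist_\infty$ is thus at most $Cn^{-3/10}\log^2n\le Cn^{-1/4}$. Summing over the ranges $[2^jn,2^{j+1}n]$ gives the first bound in \eqref{eq:alex} for every $n'$. As $n'\to\infty$, $f^{[n']}$ tends uniformly to $\id$, so Lemma \ref{lem:weak} gives the second bound.

Finally, let $f_0\in\Diff_c$. After an affine conjugation and an application of Moser's method \cite{Mo}, $f_0$ is smoothly isotopic to a map $f$ as in the statement, and hence to $f^{[n]}$. Therefore $\dist(f_0)\le\dist_\infty(f_0\circ(f^{[n]})^{-1})+\dist(f^{[n]})<\infty$.
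\end{proof}

\subsection{Singular Minimizers and the Gap}

We first show that a short regular flow cannot carry an isotopy class across an annulus.

\begin{lemma}\label{lem:sphere}
There is $c_0>0$, depending only on $V$, with the following property. Let $v$ be a regular field of length $\varepsilon<c_0$, and assume that $\varphi^v(1)$ is smooth and equals the identity on $\{1\le|x|\le3\}$. Then the diffeomorphism that equals $\varphi^v(1)$ on the unit ball, and the identity elsewhere, is smoothly isotopic to the identity in $\Diff_c$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi^v$, and let $0<\varepsilon\le\delta<1$, with $\delta$ to be chosen. Let $v=\sum_{k\ge0}\Delta_kv$ be a Littlewood--Paley decomposition. Since $s-1=d/2$, we have $\|D\Delta_kv\|_{L^2}\le C2^{-kd/2}\|v\|_V$. By the Plancherel--P\'olya inequality for band-limited functions, any $c2^{-k}$-separated points $y_j$ satisfy
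\begin{equation}\label{eq:pp}
\sum_j|D\Delta_kv(t,y_j)|^2\le C\|v(t)\|_V^2 .
\end{equation}
Define
\[
b_k(x)=\int_0^1|D\Delta_kv(t,\varphi(t,x))|\,dt,\qquad Z_k=\{x:b_k(x)>\delta2^{-k/8}\}.
\]
Points $x_j$ that are $2^{-k/2}$-separated remain $c2^{-k}$-separated along the flow, by \eqref{eq:sep}. Minkowski's inequality and \eqref{eq:pp} then give $\sum_jb_k(x_j)^2\le C\varepsilon^2$. So $Z_k$ is covered by at most $C\varepsilon^2\delta^{-2}2^{k/4}$ balls of radius $2^{-k/2}$. The sum of the diameters of all these balls, over all $k$, is at most $C\varepsilon^2\delta^{-2}$.

If $\varepsilon/\delta$ is small enough, there is thus a radius $R\in[3/2,5/2]$ such that the sphere $\Sigma=\{|x|=R\}$ meets no $Z_k$. For $x\in\Sigma$ we then have
\[
\int_0^1|Dv(t,\varphi(t,x))|\,dt\le\sum_kb_k(x)\le C\delta .
\]
Put $u_t=\varphi(t)-\id$. As $v$ is regular, $u_t(x)$ and $Du_t(x)$ are continuous in $(t,x)$. Gronwall's lemma and \eqref{eq:loglip} give $|u_t|+|Du_t|\le C\delta$ on $\Sigma$. By compactness, the same bound holds, with twice the constant, within some distance $\eta\in(0,1/2)$ of $\Sigma$, for all $t$.

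Let $\pi(x)=Rx/|x|$, and let $\kappa\in C_c^\infty((-1,1))$ equal $1$ near $0$. Define
\[
\Theta_t(x)=x+\kappa\big(2(|x|-R)\big)\,u_t(\pi(x))+\kappa\Big(\frac{|x|-R}\eta\Big)\big(u_t(x)-u_t(\pi(x))\big).
\]
On the support of the last term, $|u_t(x)-u_t(\pi(x))|\le C\delta\eta$. Hence $\|D\Theta_t-I\|_\infty\le C\delta$, with $C$ independent of $\eta$. Fix $\delta$ so that this is less than $1/2$, and then fix $c_0$. Now $\Theta_t$ is a continuous path of $C^1$ diffeomorphisms. It coincides with $\varphi(t)$ on a fixed neighborhood of $\Sigma$, and $\Theta_0=\Theta_1=\id$.

The maps $\Theta_t^{-1}\circ\varphi(t)$ are the identity near $\Sigma$. Restricting them to the ball bounded by $\Sigma$, and extending them by the identity, gives a continuous path of compactly supported $C^1$ diffeomorphisms between the two maps in the statement. Mollify this path in $(t,x)$, and join its ends to those two maps by straight segments. Diffeomorphisms are stable under small compactly supported $C^1$ perturbations, so the result is a smooth isotopy.
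\end{proof}

For $d\ge5$, the group $\pi_0(\Diff_c)$ is isomorphic to the group of homotopy $(d+1)$-spheres \cite{Ce}. It is nontrivial for $d=6$ \cite{Mi}, for all $d\equiv2\pmod4$ with $d\ge6$ \cite{KM}, and in fact for all even $d\ge6$ except $60$ \cite{WX}.

\begin{theorem}\label{th:gap}
Assume that $\Diff_c(\R^d)$ is disconnected. Then there are $\psi_n\in\Diff_c$, smoothly isotopic to the identity, with the following properties.
\begin{enumerate}
\item[(i)] $\dist(\psi_n)\to0$, whereas every regular field with $\varphi^v(1)=\psi_n$ has length at least $c_0$.
\item[(ii)] For large $n$, problem \eqref{eq:P} with target $\psi_n$ has solutions, and none of them is regular. The minimal energies of its landmark relaxations \eqref{eq:Pn} converge to a limit strictly smaller than $\dist_\infty(\psi_n)^2$.
\item[(iii)] The sequence $(\psi_n)$ is Cauchy for the Riemannian distance and converges uniformly to $\id$, but $\dist_\infty(\psi_n)\ge c_0$. Hence the natural map from the metric completion of the identity component of $\Diff_c$ to the homeomorphisms of $\R^d$ is not injective.
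\end{enumerate}
\end{theorem}

\begin{proof}
By Moser's method, there is a volume-preserving $f$, supported in $(1,3)^d$, that is not isotopic to the identity in $\Diff_c$. Let $\tau$ be the translation by $4e_1$. For $n$ so large that $f^{[n]}$ is supported in the open unit ball, define
\[
\psi_n=f^{[n]}\circ\tau\circ(f^{[n]})^{-1}\circ\tau^{-1}.
\]
Sliding $\tau$ to the identity gives a smooth isotopy from $\psi_n$ to $\id$. Translations are uniformly bounded on $V$, so \eqref{eq:alex} gives $\dist(\psi_n)\le Cn^{-1/4}$. On the other hand, $\psi_n$ equals $f^{[n]}$ on the unit ball and is the identity on $\{1\le|x|\le3\}$. Since $f^{[n]}$ is not isotopic to the identity, Lemma \ref{lem:sphere} completes the proof of (i).

Statement (ii) follows from (i), Lemma \ref{lem:weak} and Theorem \ref{th:land}. For (iii), the factors of $\psi_n$ and $\psi_{n'}$ that are supported near $0$ commute with those supported near $4e_1$. The first bound in \eqref{eq:alex} then gives $\dist_\infty(\psi_n\circ\psi_{n'}^{-1})\le Cn^{-1/4}$ for $n'\ge n$. The uniform convergence to $\id$ is clear, and the lower bound is contained in (i).
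\end{proof}

\section{Discussion}\label{sec:disc}

The landmark relaxation converges to the matching problem at the critical order in all the cases considered here. On the circle its limit is a smooth geodesic, so that every smooth shape is reached from the round one by Weil--Petersson shooting with a smooth initial momentum. In the dimensions covered by Theorem \ref{th:gap}, the same relaxation can converge to singular flows, and to a distance different from the Riemannian one. The description of the group of flows and of the metric completion given in \cite{BV} therefore does not extend to $s=d/2+1$.

Two questions are not answered by our results. First, the obstruction in Theorem \ref{th:gap} is topological, and it is absent when $\Diff_c$ is connected, in particular for $d=2$ and $d=3$. We do not know whether minimizers are smooth in those dimensions. Second, Theorem \ref{th:gap} shows that the infimum over smooth paths is larger than the true minimum, but it does not say whether this larger infimum is attained.

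\section{Appendix}
\subsection{Proof of Lemma \ref{lem:F}}

Let $\nu=\min(|\xi|,|\eta|)$, $M=\max(|\xi|,|\eta|)$ and $\zeta=\xi+\eta$. We claim that
\begin{equation}\label{eq:fbound}
|f(\xi,\eta)|\le C\br\nu^2 .
\end{equation}
For $\zeta=0$ we have $f=-\xi^2$. By symmetry we may otherwise assume $\zeta>0$ and $\xi\ge\eta$. Let $N_0=(\xi+\zeta)|\eta|^3+(\eta+\zeta)|\xi|^3$, and let $f_0$ be the symbol \eqref{eq:f} for $a(k)=|k|^3$. Expanding the products gives
\[
\begin{array}{lll}
N_0=\zeta^2(\xi^2+\eta^2)-2\xi^2\eta^2,&\quad f_0=-\xi^2\eta^2/\zeta^2&\quad\text{if }\eta\ge0,\\[2pt]
N_0=\zeta^3(\xi-\eta),&\quad f_0=-\eta^2&\quad\text{if }\eta<0 .
\end{array}
\]
In both cases $|f_0|\le\nu^2$ and $|N_0|\le CM\zeta^3$. Now write $a(k)=|k|^3+b(k)$. Then
\[
f-f_0=\frac\zeta{2a(\zeta)}\Big((\xi+\zeta)b(\eta)+(\eta+\zeta)b(\xi)-\frac{N_0}{\zeta^3}\,b(\zeta)\Big).
\]
By \eqref{eq:a}, this is $O(\br M^2\br\zeta^{-2})$. Since $\br M\le\br\zeta+\br\nu\le2\br\zeta\br\nu$, the claim follows.

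For (a), put $U(\xi)=\br\xi^{3/2}|\hat u(\xi)|$, and define $U'$ from $u'$ in the same way. By \eqref{eq:fbound}, the sum of the absolute values of the Fourier coefficients of $F(u,u')$ is at most
\[
C\sum_{\xi,\eta}\frac{U(\xi)U'(\eta)}{\br\xi+\br\eta}\le C\|U\|_{\ell^2}\|U'\|_{\ell^2},
\]
where the last step is Hilbert's inequality.

For (b) and (c), the Cauchy--Schwarz inequality shows that $F$ is bounded from $H^\alpha\times H^\beta$ to $H^\sigma$ as soon as
\[
\sup_\zeta\ \br\zeta^{2\sigma}\sum_{\xi+\eta=\zeta}\br\nu^4\br\xi^{-2\alpha}\br\eta^{-2\beta}<\infty .
\]
Split the sum into the regions $|\xi|\le|\zeta|/2$, $|\eta|\le|\zeta|/2$, and the remainder, in which $\br\xi$ and $\br\eta$ are comparable. Up to constants, the three contributions are at most
\[
\br\zeta^{2\sigma-2\beta}\sum_{|\xi|\le|\zeta|}\br\xi^{4-2\alpha},\qquad
\br\zeta^{2\sigma-2\alpha}\sum_{|\eta|\le|\zeta|}\br\eta^{4-2\beta},\qquad
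\br\zeta^{2\sigma}\sum_{|\xi|\ge|\zeta|/2}\br\xi^{4-2\alpha-2\beta}.
\]
For $\alpha=3/2$, $\beta=\sigma+1$ and $0<\sigma<3/2$, each of them is bounded, which proves (b). For $\alpha=\beta=\rho+1$, $\sigma=\rho+1/4$ and $\rho\ge3/4$, the first two are at most $\br\zeta^{-3/2}\sum_{|\xi|\le|\zeta|}\br\xi^{1/2}\le C$, and the third is $O(\br\zeta^{3/2-2\rho})$. This proves (c). \qed

\end{document}
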